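\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ques}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\KK}{\mathrm{K3}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\SO}{\mathrm{SO}}
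\newcommand{\SU}{\mathrm{SU}}
\newcommand{\BO}{B\mathrm O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Anomalous topological order in (2+1) dimensions]{Instantons Are the Only Obstruction to Anomalous Topological Order in (2+1) Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which 't Hooft anomalies of (2+1)d systems can be carried by a symmetric topological order. The symmetry may be bosonic or fermionic, and may include compact Lie groups, time reversal, space groups and finite one-form symmetries. We prove that an anomaly of finite order is carried by a unitary topological quantum field theory (TQFT) with a unique vacuum if and only if it is trivial on every background on the $4$-sphere. For ordinary symmetries, the only source of symmetry-enforced gaplessness is therefore the one found by Wang and Senthil: a theta angle $\pi$ for a nonabelian group in the presence of time reversal. We show that symmetry extension succeeds exactly when the anomaly is also trivial on the K3 surface. To reach the remaining anomalies we construct, from a mirror-invariant link polynomial, a reflection-positive pin$^+$ theory whose anomaly generates $\Z/16$. In contrast with (3+1)d, every anomaly of a finite symmetry is realized, whether or not it lies in supercohomology.
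\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The surface of a three-dimensional symmetry-protected topological phase has an 't Hooft anomaly, so it cannot be both symmetric and trivially gapped. Vishwanath and Senthil~\cite{VS} observed that it can be symmetric and gapped if it hosts anyons, and such surface topological orders were soon proposed for topological insulators and superconductors. Wang and Senthil~\cite{WS} then found a superconductor, in class CI, for which none exists, and called this \emph{symmetry-enforced gaplessness}. Further examples followed~\cite{SKWS,WNMXS}. C\'ordova and Ohmori~\cite{CO1,CO2} derived general obstructions in all dimensions and asked whether there are others. In the dimension where the subject began, the problem is the following.

\begin{ques}\label{q:main}
Which anomalies of (2+1)d systems are carried by a symmetric topological order, and how is such a topological order built?
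\end{ques}

The main tool for existence is \emph{symmetry extension}~\cite{WWW,Tac}. One enlarges the symmetry by a finite group $K$ so that the anomaly vanishes, and then gauges $K$. Debray, Ye and Yu~\cite{DYY1,DYY2} used it to answer the (3+1)d version of Question~\ref{q:main} for finite unitary fermionic symmetries: the anomalies that can be realized are those coming from supercohomology. They left open the case of Lie groups and the construction with time reversal.

In (2+1)d, symmetry extension has been carried out for finite groups, for bosonic anomalies~\cite{WWW,Tac} and for the layers of supercohomology~\cite{KOT,LW}. Here it cannot be the whole answer, because most (2+1)d topological orders are not finite gauge theories. The odd classes in the $\Z/16$ of time-reversal anomalies lie beyond supercohomology, and yet they are expected to be carried by $\SO(3)_3$ Chern--Simons theory~\cite{FCV,ABHS}. Tata, Kobayashi, Bulmash and Barkeshli~\cite{TKBB} gave a state sum for the corresponding bulk, leaving its bordism invariance unproved.

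In this paper we answer Question~\ref{q:main}, treating Lie groups, time reversal and beyond-supercohomology anomalies together.

\subsection{Symmetry types and their anomalies}\label{ss:types}

\begin{defn}\label{def:type}
A \emph{symmetry type} is a fibration $\xi\colon B\to\BO$ with $B$ connected, such that $\pi_1B$ is virtually polycyclic, $\pi_2B$ and $\pi_4B$ are finitely generated, $\pi_3B=0$, and $\xi_*\colon\pi_4B\to\pi_4\BO\cong\Z$ is onto. A \emph{$B$-manifold} is a compact smooth manifold with a lift of its stable tangent bundle to $B$. We say that $B$ \emph{has time reversal} if $w_1(\xi)\neq0$.
\end{defn}

The basic examples come from a Lie group $G$ with compact identity component and virtually polycyclic $\pi_0G$, together with a class $s\in H^1(BG;\Z/2)$ marking the antiunitary elements. The \emph{bosonic} type describes manifolds with a $G$-bundle and an identification of $w_1$ with $s$. Given also $\omega\in H^2(BG;\Z/2)$, the \emph{fermionic} type describes $(BG,s,\omega)$-twisted spin manifolds, as in~\cite{DYY1}. In both cases $\pi_3B=\pi_2G=0$ and $\pi_4B=\Z\oplus\pi_3G$. Space groups are included through the crystalline equivalence principle~\cite{TE}. Adding a finite one-form symmetry, or passing to a finite $2$-group, also gives a symmetry type.

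An \emph{anomaly} is a character $\alpha\colon\Omega_4^B\to\mathrm U(1)$ of the four-dimensional bordism group. Its \emph{deformation class} is its restriction to the torsion subgroup $\Tors\Omega_4^B$. For compact $G$ these are all the deformation classes of reflection-positive invertible 4d theories~\cite{FH}. The group $\Omega_4^B$ is finitely generated, so every deformation class contains an anomaly of finite order.

Two kinds of elements of $\Omega_4^B$ control the answer (see Lemma~\ref{lem:fiber}). The classes of $S^4$, with all of its $B$-structures, form the \emph{instanton subgroup} $\cI$. The K3 surface with trivial internal background gives a class $[\KK]$, well defined up to sign and up to $\cI$.

\subsection{Main results}

By a \emph{topological order} we mean a unitary 3d TQFT with a unique vacuum. The precise axioms are in Definition~\ref{def:TO}.

\begin{maintheorem}\label{thmA}
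Let $B$ be a symmetry type.
\begin{enumerate}
\item An anomaly of finite order is carried by a topological order if and only if it is trivial on $\cI$.
\item A deformation class contains the anomaly of a topological order if and only if it is trivial on $\cI\cap\Tors\Omega_4^B$.
\end{enumerate}
\end{maintheorem}

The obstruction itself is known~\cite{WS,GHOTY,CO1}. What is new is that there is no other. For ordinary symmetries the criterion is a finite list of signs. For a simple ideal $\fh$ of the Lie algebra of $G$, let $i_\fh\in\Omega_4^B$ be the class of $S^4$ with the basic $\fh$-instanton.

\begin{cor}\label{cor:Lie}
Let $B$ be the bosonic or fermionic symmetry type of a Lie group $G$ as above. If an antiunitary element of $G$ preserves $\fh$, then $2i_\fh=0$. A deformation class $a$ is realized by a topological order if and only if $a(i_\fh)=1$ for all such $\fh$.

In particular, every deformation class is realized if $G$ is discrete, if its identity component is a torus, or if it has no antiunitary elements. For any $G$, twice any deformation class is realized.
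\end{cor}

The next theorem says how the topological order is built, and gives the exact range of the symmetry extension method. A \emph{finite extension} of $B$ is a fibration $p\colon\wt B\to B$ with fiber $BK$, where $K$ is a finite group. An extension $1\to K\to H\to G\to1$ gives an example.

\begin{maintheorem}\label{thmB}
Let $\alpha$ be an anomaly of finite order that is trivial on $\cI$. There is a finite extension with $p^*\alpha=1$ if and only if $\alpha(\KK)=1$. In every case, $\alpha$ is carried by the result of gauging a finite solvable group in
\begin{enumerate}
\item the trivial theory, if $\alpha(\KK)=1$;
\item a product of $\SU(2)$ Chern--Simons theories, if $\alpha(\KK)\ne1$ and $B$ has no time reversal;
\item the theory $Z_Q$ of Theorem~\ref{thmC}, if $\alpha(\KK)\neq1$ and $B$ has time reversal.
\end{enumerate}
\end{maintheorem}

Thus a single non-abelian theory accounts for everything that symmetry extension misses in the presence of time reversal.

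\begin{maintheorem}\label{thmC}
There is a topological order $Z_Q$ on pin$^+$ $3$-manifolds whose anomaly $\beta$ satisfies $\beta(\KK)=-1$. Hence $\beta$ generates $\Hom(\Omega_4^{\Pin^+},\mathrm U(1))\cong\Z/16$.
\end{maintheorem}

The anyons of $Z_Q$ are those of $\SO(3)_3$ together with a semion, so Theorem~\ref{thmC} confirms the proposal of~\cite{FCV} up to this abelian factor. The semion turns the link invariant into a value of the $Q$-polynomial of Brandt--Lickorish--Millett and Ho~\cite{BLM,Ho}. This polynomial depends on neither framings nor orientations, and is unchanged by mirror reflection. Its skein theory therefore makes sense in non-orientable manifolds with no further coherence data.

\begin{rem}
Our results concern TQFTs. We do not claim that a given ultraviolet theory flows to the topological order we build, and we do not consider gapped phases that have no TQFT description. We allow a one-form symmetry to act nontrivially on anyons, whereas~\cite{CO1} counts this as symmetry breaking.
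\end{rem}

\subsection{Outline}
In \S\ref{s:TO} we define anomalous topological orders and show that finite gauging preserves them. In \S\ref{s:ext} we determine which anomalies a finite extension can trivialize. In \S\ref{s:pin} we construct $Z_Q$. In \S\ref{s:proofs} we finish the proofs and give examples, and we conclude in \S\ref{s:conclusion}. Appendix~\ref{app} contains the computations with modular categories used in \S\ref{s:pin}.

\section{Anomalous topological orders and finite gauging}\label{s:TO}

\subsection{The axioms}
Consider the groupoid whose objects are closed three-dimensional $B$-manifolds and whose morphisms are $B$-bordisms, taken up to bordism relative to the boundary. The inverse of $W$ is the reversed bordism $\ol W$. An anomaly $\alpha$ extends to a symmetric monoidal functor from this groupoid to Hermitian super lines, uniquely up to isomorphism~\cite{FH,Yon}. We also call this functor $\alpha$. An isomorphism of $B$-manifolds acts through its mapping cylinder.

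Let $M_1,\dots,M_n$ be three-dimensional $B$-manifolds with the same boundary $\Sigma$, and put $M_{ij}=\ol M_i\cup_\Sigma M_j$. Attaching $M_j\times[0,1]$ gives a bordism from $M_{ij}\sqcup M_{jk}$ to $M_{ik}$, and hence an associative product on the lines $\alpha(M_{ij})$. A system of \emph{matrix units} is a choice of unit vectors $t_{ij}\in\alpha(M_{ij})$ with $t_{ij}t_{jk}=t_{ik}$. It forces $t_{ii}=\alpha(M_i\times[0,1])(1)$. To get one, choose the $t_{1j}$ with $j>1$ freely and solve for the rest. Two systems differ by $t_{ij}\mapsto\ol u_iu_jt_{ij}$ with $|u_i|=1$.

\begin{defn}\label{def:TO}
A \emph{topological order with anomaly $\alpha$} assigns a partition function $Z(M)\in\alpha(M)$ to each closed three-dimensional $B$-manifold, subject to the following axioms.
\begin{enumerate}
\item[(Z1)] \emph{Invariance.} $Z$ is preserved by isomorphisms, $Z(\varnothing)=1$, and $Z(M\sqcup M')=Z(M)\otimes Z(M')$.
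\item[(Z2)] \emph{Reflection positivity and finiteness.} For $M_1,\dots,M_n$ as above, the \emph{Gram matrix} $(z_{ij})$ defined by $Z(M_{ij})=z_{ij}t_{ij}$ is positive semidefinite. Its rank is bounded by a constant depending only on $\Sigma$.
\item[(Z3)] \emph{Unique vacuum.} There is $\lambda>0$ such that $Z(\partial D)=\lambda^{-1}\alpha(D)(1)$ for every $4$-disc $D$ with a $B$-structure, and $Z(M')=\lambda\,\alpha(U)Z(M)$ for every $B$-bordism $U\colon M\to M'$ consisting of one $1$-handle.
\end{enumerate}
\end{defn}

A unitary TQFT with anomaly $\alpha$ and a one-dimensional state space on $\partial D^3$ satisfies these axioms. The $z_{ij}$ are inner products of states. Every $B$-structure on the $4$-disc is isomorphic to a product structure on $D^3\times[0,1]$, so $\lambda^{-1}$ is the squared norm of the state $v$ prepared by $D^3$. The second half of (Z3) says that the identity operator on $\partial D^3$ is $\lambda vv^\dagger$.

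Conversely, the axioms produce a functorial theory. Let $\mathrm{Bord}_\partial^B$ be the category of bulk--boundary spacetimes. Its objects are three-dimensional $B$-manifolds $H$, possibly with boundary. Its morphisms $H\to H'$ are four-dimensional $B$-bordisms with corners, whose free boundary is a bordism from $\partial H$ to $\partial H'$. For $W\colon\varnothing\to\varnothing$ define $z(W)\in\C$ by $Z(\partial W)=z(W)\alpha(W)(1)$.

\begin{prop}\label{prop:functor}
For a topological order $Z$, there is a symmetric monoidal dagger functor from $\mathrm{Bord}^B_\partial$ to finite-dimensional super Hilbert spaces that sends $W\colon\varnothing\to\varnothing$ to $z(W)$ and $D^3$ to $\C$.
\end{prop}

\begin{proof}
We use the universal construction~\cite{BHMV} and the reconstruction argument of McNamara--Wang~\cite{MW}. For $W_i\colon\varnothing\to H$, the vectors $\alpha(\ol W_i\circ W_j)(1)$ are matrix units, so $(z(\ol W_i\circ W_j))$ is a Gram matrix. Linearize $\mathrm{Bord}_\partial^B$, and divide by the morphisms all of whose closures have $z=0$. By (Z1) and (Z2), the quotient is a rigid symmetric $C^*$-category with finite-dimensional morphism spaces and $\End(\varnothing)=\C$. After adding sums and subobjects, the Doplicher--Roberts theorem~\cite{DR} gives a symmetric monoidal dagger functor to super Hilbert spaces. By (Z3), the half-ball $\varnothing\to D^3$ is invertible in the quotient.
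\end{proof}

We work with partition functions from now on, since they also cover manifolds that do not bound. The obstruction takes one line.

\begin{prop}\label{prop:nogo}
The anomaly of a topological order is trivial on $\cI$.
\end{prop}

\begin{proof}
Write $S^4=\ol{D'}\circ D$ for two discs with the same boundary. By (Z3), $\alpha(D)(1)=\lambda Z(\partial D)=\alpha(D')(1)$. Hence $\alpha(S^4)=\alpha(D')^{-1}\alpha(D)=1$.
\end{proof}

\subsection{Gauging}
Topological orders pull back along maps over $\BO$, and can be transported along isomorphisms of anomalies. They also push forward along finite extensions, by the finite path integral of~\cite{FQ}.

Let $p\colon\wt B\to B$ be a finite extension with fiber $BK$. Then $\pi_i\wt B=\pi_iB$ for $i\geq3$, the group $\pi_2\wt B$ is a subgroup of $\pi_2B$, and $\pi_1\wt B$ is an extension of $\pi_1B$ by a quotient of $K$. So $\wt B$ is again a symmetry type. A composite of finite extensions is a finite extension, whose group is an extension of the two groups.

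The lifts to $\wt B$ of a $B$-manifold $M$ form a finite groupoid $\Lift(M)$. Integration over a finite groupoid means summing over isomorphism classes with weights $1/|\Aut|$. It may be performed one homotopy fiber at a time.

\begin{lem}\label{lem:gauge}
Let $Z_0$ be a topological order for $\wt B$ with anomaly $p^*\alpha$. Then
\[
Z(M)=\int_{\mathfrak s\in\Lift(M)}Z_0(M,\mathfrak s)\in\alpha(M)
\]
is a topological order for $B$ with anomaly $\alpha$.
\end{lem}

\begin{proof}
An isomorphism of lifts covers the identity of the $B$-manifold $M$, so the integrand is well defined. Axiom (Z1) is clear.

For (Z2), $\Lift(M_{ij})$ is the homotopy fiber product of $\Lift(M_i)$ and $\Lift(M_j)$ over $\Lift(\Sigma)$. Therefore
\[
z_{ij}=\int_{\mathfrak r\in\Lift(\Sigma)}\ \int_{\mathfrak s\in\Lift(M_i)_{\mathfrak r}}\ \int_{\mathfrak s'\in\Lift(M_j)_{\mathfrak r}}z^0_{(i,\mathfrak s),(j,\mathfrak s')}.
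\]
For fixed $\mathfrak r$, the integrand is a Gram matrix of $Z_0$ for the boundary $(\Sigma,\mathfrak r)$, taken with the same matrix units $t_{ij}$. So $(z_{ij})$ is positive semidefinite, and its rank is at most the sum over $\mathfrak r$ of the rank bounds for $Z_0$.

For (Z3), a disc and its boundary each have one lift up to isomorphism, with automorphism group $K$. Let $U\colon M\to M'$ be a $1$-handle. Up to homotopy, $U$ is $M'$ with a $3$-cell attached, so $\Lift(U)\simeq\Lift(M')$. It is also $M$ with a $1$-cell attached, so the homotopy fibers of $\Lift(U)\to\Lift(M)$ are sets of size $|K|$. Hence (Z3) holds with $\lambda=|K|\lambda_0$, where $\lambda_0$ is the constant of $Z_0$.
\end{proof}

\section{Trivializing anomalies by symmetry extension}\label{s:ext}

As in~\cite{Tac,DYY1}, we remove an anomaly one layer at a time. To accommodate Lie groups and infinite groups, we take the layers over the second Postnikov stage $P$ of $B$. Let $C$ be the fiber of $B\to P$. Since $\pi_3B=0$, the space $C$ is $3$-connected, and $H_4(C)=\pi_4B$.

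\subsection{Instantons and the K3 surface}

\begin{lem}\label{lem:fiber}
The groups $\Omega_q^C$ for $q=0,1,2,3$ are $\Z$, $\Z/2$, $\Z/2$ and $0$. The fundamental class identifies $\Omega_4^C$ with $\xi_*^{-1}(24\Z)\subset\pi_4B$. Its image in $\Omega_4^B$ is generated by $\cI$, which is the image of $\ker\xi_*$, and by the class of the K3 surface with any $C$-structure. If $B$ has time reversal, then $2[\KK]\in\cI$.
\end{lem}

\begin{proof}
Since $C$ is $3$-connected and $\pi_4^s=0$, the Atiyah--Hirzebruch spectral sequence gives $\Omega_q^C=\pi_q^s$ for $q\leq2$ and an exact sequence
\[
0\to\Omega_4^C\to\pi_4B\to\pi_3^s\to\Omega_3^C\to0.
\]
Up to sign, the middle map is $\xi_*$ followed by the $J$-homomorphism $\Z\to\pi_3^s=\Z/24$. Both are onto, which gives the groups.

The classes represented by $S^4$ are those in $\ker\xi_*$, and every $B$-structure on $S^4$ comes from a $C$-structure. The stable tangent bundle of K3 is pulled back along a degree-one map to $S^4$ from $\pm24\in\pi_4\BO$. Lifting this element to $\pi_4B$ gives a $C$-structure, and the class of any $C$-structure on K3 generates $\Omega_4^C/\ker\xi_*\cong\Z$.

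A loop $g$ in $B$ acts on $\Omega_4^C$ by $(-1)^{w_1(g)}g_*$, without changing images in $\Omega_4^B$. Also $\xi_*g_*=\xi_*$. So if $w_1(g)\neq0$, then $[\KK]+g[\KK]\in\ker\xi_*$.
\end{proof}

\subsection{Killing cohomology classes}

\begin{lem}\label{lem:kill}
Let $P$ be a connected $2$-type with $\Gamma=\pi_1P$ virtually polycyclic and $A=\pi_2P$ finitely generated. Let $\Lambda$ be a finite $\Gamma$-module and $x\in H^k(P;\Lambda)$, with $k\ge2$. Then $x$ pulls back to zero along some fibration $\wt P\to P$ with fiber $BK$, where $K$ is finite and solvable.
\end{lem}

\begin{proof}
Such fibrations compose, and they preserve the hypotheses on $P$. So we may proceed in steps.

\emph{Case 1: $k=2$.} The class $x$ classifies a fibration with fiber $B\Lambda$, on whose total space it vanishes.

\emph{Case 2: $x$ is pulled back from $B\Gamma$.} Virtually polycyclic groups are good in the sense of Serre~\cite[I.2.6]{Ser}: each class with finite coefficients is inflated from a finite quotient. So we may work over a finite group. Embedding $\Lambda$ in a coinduced module shows that $x$ is the image, under a connecting homomorphism, of a class of degree $k-1$ with finite coefficients. Repeat this until the degree is $2$, and apply Case 1. Connecting homomorphisms commute with pullback, so $x$ is killed as well.

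\emph{Case 3: general $x$.} For any $N\geq1$ we can replace $A$ by $NA$, as follows. By Case 2, kill the reduction of the $k$-invariant in $H^3(\Gamma;A/NA)$. The quotient map $A\to A/NA$ then extends to a class in $H^2(P;A/NA)$. Killing that class by Case 1 gives a $2$-type with $\pi_2=NA$.

Do this once to make $A$ torsion-free. Then do it with an $N$ that annihilates $\Lambda$. The map $K(NA,2)\to K(A,2)$ is multiplication by $N^j$ on $H_{2j}$, and odd homology vanishes. So it is zero on $H^q(-;\Lambda)$ for $q>0$. Pullback is therefore zero on the rows $q>0$ of the Serre spectral sequences over the first Postnikov stages, and it raises the filtration of $x$ unless that filtration is already $k$. After at most $k$ repetitions, $x$ is pulled back from the first Postnikov stage, and Case 2 applies.
\end{proof}

\begin{prop}\label{prop:triv}
Let $\alpha$ be an anomaly of finite order. There is a finite extension with $p^*\alpha=1$ if and only if $\alpha$ is trivial on $\cI$ and on $[\KK]$. In that case $K$ may be taken solvable.
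\end{prop}

\begin{proof}
Since $C$ is $3$-connected, $C\to B$ lifts to every finite extension. With Lemma~\ref{lem:fiber}, this proves necessity.

For the converse, use the James spectral sequence~\cite{Tei} of $C\to B\to P$,
\[
E^2_{j,q}=H_j(P;\Omega_q^C)\Longrightarrow\Omega^B_{j+q},
\]
with local coefficients. In total degree $4$ its terms are finitely generated. Let $F_0\subset\dots\subset F_4=\Omega_4^B$ be the resulting filtration. By Lemma~\ref{lem:fiber}, $\alpha$ is trivial on $F_0$, and $F_1=F_0$.

Suppose that $\alpha$ is trivial on $F_{j-1}$, where $2\le j\le4$. It induces a character of $E^\infty_{j,4-j}$, which is a subquotient of $E^2_{j,4-j}$. This character is induced by a character $\phi$ of $E^2_{j,4-j}$ of some finite order $N$. By the universal coefficient theorem, $\phi$ is evaluation against a class $x\in H^j(P;\Lambda)$. Here $\Lambda=\Z/2$ for $j=2,3$, and $\Lambda$ is $\Z/N$ twisted by $w_1(\xi)$ for $j=4$.

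Kill $x$ by Lemma~\ref{lem:kill}, and put $\wt B=B\times_P\wt P$. This is a finite extension of $B$, and $\wt B\to\wt P$ has the same fiber $C$. By naturality of the spectral sequence, the pullback of $\alpha$ is trivial on the $j$th filtration step of $\Omega_4^{\wt B}$. After three such steps it is trivial.
\end{proof}

\section{A time-reversal invariant topological order that detects K3}\label{s:pin}

This section proves Theorem~\ref{thmC}. We build the bulk from handle decompositions, following Roberts~\cite{Rob} and Walker~\cite{Wal}; see~\cite{CGHP} for a detailed oriented version and~\cite{BBCJW} for bosonic theories with reflections. The way fermion lines give rise to pin structures follows the physical picture of~\cite{TKBB}.

\subsection{Skein modules without orientations}
There is a unique invariant $Q$ of unoriented, unframed links in $S^3$ such that $Q(\varnothing)=1$, adding a split unknot multiplies $Q$ by $-(1+\sqrt2)$, and
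\begin{equation}\label{eq:skein}
Q(L_+)+Q(L_-)=-\sqrt2\,\bigl(Q(L_0)+Q(L_\infty)\bigr).
\end{equation}
Here $L_\pm$ differ at one crossing, and $L_0,L_\infty$ are its two smoothings. Up to normalization, $Q$ is the polynomial of~\cite{BLM,Ho} evaluated at $-\sqrt2$. The defining relations are real and mirror symmetric. Hence $Q$ is real and is invariant under \emph{all} diffeomorphisms of $S^3$.

A linear combination of tangles in a ball, with fixed endpoints, is \emph{negligible} if $Q$ vanishes on its union with every tangle in the complementary ball. Let $M$ be a compact $3$-manifold, orientable or not. Its \emph{skein module} $\cS(M)$ is the complex span of the isotopy classes of links in $M$, modulo negligible combinations inserted in embedded balls. The invariant $Q$ identifies $\cS(S^3)$ with $\C$. We write $\ol a$ for the mirror image of a skein $a$ with conjugated coefficients.

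Tangles in $D^2\times[0,1]$ with endpoints on the first coordinate axis of $D^2$ form a ribbon category. Let $\cA$ be obtained from it by dividing by negligible morphisms and adding sums and summands. Let $X\in\cA$ be the one-point object. Reflection in the second coordinate of $D^2$ gives a linear monoidal involution $\tau$ of $\cA$, which fixes $X$ and reverses the braiding. We prove the following in Appendix~\ref{app}.

\begin{prop}\label{prop:cat}\hfill
\begin{enumerate}
\item On tangles in a ball with $2n$ given endpoints, modulo negligible ones, the Hermitian form $(-1)^nQ(\ol a\cup b)$ is positive definite.
\item $\cA$ is a ribbon fusion category. Its simple objects $a$ are self-dual, have real dimensions $d_a$, and each occurs in some $X^n$ with $n\le4$. The transparent ones are $1$ and an object $f\subset X^4$ with $f\otimes f\cong1$, dimension $1$ and twist $-1$.
\item Put $\varpi=\sum_ad_a\,a$ and $\Delta=\sum_ad_a^2$. Suppose that surgery on an $n$-component framed link in $S^3$ gives $S^3$, and that its linking matrix is even of signature $\pm16$. Then the link, colored by $\varpi$, evaluates to $-(2\Delta)^{n/2}$.
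\end{enumerate}
\end{prop}

We can thus draw $\cA$-colored ribbon graphs in any oriented open subset of $M$. For a framed knot $\gamma$ with a solid torus neighborhood, let $\varpi(\gamma)$ be $\gamma$ colored by $\varpi$. Both $\tau$ and complex conjugation permute the simple objects and preserve their dimensions. So $\varpi(\gamma)$ is real, and does not depend on the orientation of $\gamma$ or of its neighborhood.

We use three standard properties~\cite{Rob,Bru}. First, $\varpi^2=\Delta\varpi$. Second, any strand may be slid over $\varpi(\gamma)$. Third, a $\varpi$-colored meridian acts on a strand with simple color $a$ by $\Delta$ if $a\in\{1,f\}$, and by $0$ otherwise.

\subsection{Fermion loops and pin structures}
For a manifold $N$ of dimension $n=3$ or $4$, let $\cF(N)$ be its bundle of orthonormal $(n-1)$-frames. The fiber is $\SO(n)$. Let $\varepsilon\in\pi_1\cF(N)$ be the class of the nontrivial loop in the fiber.

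The involution $\tau$ preserves the $f$-isotypic block of $\End(X^4)$, which is a matrix algebra. It acts there as conjugation by a diagonalizable matrix, so it fixes a minimal idempotent $\mathsf p$. It acts on the line $\Hom(\mathsf p\otimes\mathsf p,1)$ by a sign $\kappa$.

A \emph{ribbon knot} $\gamma\subset M$ is an oriented knot with a nowhere-zero normal vector field $v$. Its tangent vector and $v$ define a loop in $\cF(M)$. A neighborhood of $\gamma$ is $D^2\times[0,1]$, with $v$ along the first axis and with the ends glued by $\id$ or by $\tau$. Let $F_\gamma$ be the closure of $\mathsf p$ in this neighborhood. It is well defined because $\tau\mathsf p=\mathsf p$. Since $f$ is transparent, adding $F_\gamma$ to a link gives a well-defined operator on $\cS(M)$. Put $\Phi_\gamma=-F_\gamma$.

\begin{lem}\label{lem:fermion}
For connected $M$, the operators $\Phi_\gamma$ commute and define a representation of $\pi_1\cF(M)$ on $\cS(M)$. They satisfy $\Phi_\varepsilon=-1$ and $\Phi_\gamma^2=\kappa^{w_1(\gamma)}$.
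\end{lem}

\begin{proof}
By transparency, $F_\gamma$ is unchanged by crossing changes. So it depends only on the regular homotopy class of the ribbon knot. These classes correspond bijectively to free homotopy classes of loops in $\cF(M)$~\cite{Sma}. The operators commute because they add disjoint knots.

Move two ribbon knots so that they run parallel in a small ball. Their concatenation is obtained by replacing the two parallel strands by a crossing, and the braiding of $f$ with itself is $-\id$. Hence $F_{\gamma\gamma'}=-F_\gamma F_{\gamma'}$, and $\Phi$ is multiplicative. A planar unknot represents $\varepsilon$ and has $F=d_f=1$.

Finally, take two parallel copies of $\gamma$, and factor $\mathsf p\otimes\mathsf p$ through the unit object. Carrying the morphism $\mathsf p\otimes\mathsf p\to1$ once around $\gamma$ multiplies it by $\kappa^{w_1(\gamma)}$ and removes both loops.
\end{proof}

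For the moment, ``pin'' means pin$^+$ if $\kappa=1$ and pin$^-$ if $\kappa=-1$. We will find that $\kappa=1$. The space $\cF(N)$ is the quotient of the full frame bundle by $\mathrm O(1)$. So a pin structure is, in particular, a principal $\Pin^\kappa(1)$-bundle over $\cF(N)$. Fix a character of the four-element group $\Pin^\kappa(1)$ that sends $-1$ to $-1$. Holonomy then gives a character $\chi$ of $\pi_1\cF(N)$ with
\[
\chi(\varepsilon)=-1,\qquad\chi(\gamma)^2=\kappa^{w_1(\gamma)}.
\]
For a connected pin $3$-manifold $M$, possibly with boundary, define
\[
\cL(M)=\cS(M)\big/\mathrm{span}\{\Phi_\gamma a-\chi(\gamma)a\}.
\]
Then $\cL(S^3)=\C$, with the empty link as basis.

The character of a level set of a pin bordism is the restriction of the character of the bordism, where frames are completed by the upward normal. This has two consequences. The characters at the two ends of a handle agree on loops away from the surgery. Also, the framed attaching and belt circles of a $2$-handle represent $\varepsilon$ inside the handle, so the operators $F$ of these circles act on $\cL$ as $1$.

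\subsection{The bulk theory}

\begin{lem}\label{lem:surgery}
Let $M$ be a connected pin $3$-manifold, and let $M'$ result from an interior surgery whose trace is a pin bordism.
\begin{enumerate}
\item For a $1$-handle, moving links off the attaching balls gives an isomorphism $\iota\colon\cL(M)\to\cL(M')$.
\item For a $2$-handle with attaching circle $\gamma$ and belt circle $\gamma'$, the formula
\[
\mu(a)=(2\Delta)^{-1/2}\,a\cup\varpi(\gamma'),\qquad a\text{ disjoint from }\gamma,
\]
defines an isomorphism $\cL(M)\to\cL(M')$. Its inverse is the map $\mu$ of the reversed handle.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Links and their isotopies generically avoid two points, so $\iota$ is well defined on skein modules. Let $S\subset M'$ be the belt sphere, and let $\delta$ be a ribbon knot crossing $S$ once.

Define a cutting map $c\colon\cS(M')\to\cS(M)$ as follows. Cut a link along $S$, and fill the two new spheres with balls containing $\sum_ke_k\otimes e^k$. Here $(e_k)$ and $(e^k)$ are dual bases of the tangle spaces of the two balls, which $Q$ pairs perfectly. By the defining property of dual bases, the result is unchanged when a tangle is moved across $S$. So $c$ is isotopy invariant. It respects the skein relations, since any ball can be moved off $S$. We have $c\iota=\id$, and $c\,\Phi_\delta\,\iota=0$ because $\Hom(1,f)=0$.

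Every skein is a sum of skeins that meet $S$ in one strand with a simple color $a$. A $\varpi$-colored circle in $S$ around this strand bounds a disc on the other side of $S$, so it acts by $\Delta$. Hence the skein vanishes unless $a\in\{1,f\}$. If $a=1$ it lies in the image of $\iota$. If $a=f$, it does so after applying $\Phi_\delta$. Using $c$ and $c\,\Phi_\delta$, we conclude that
\[
\cS(M')=\iota\,\cS(M)\oplus\Phi_\delta\,\iota\,\cS(M),
\]
with both summands isomorphic to $\cS(M)$. The group $\pi_1\cF(M')$ is generated by $\pi_1\cF(M)$ and $\delta$, and $\Phi_\delta^2=\chi(\delta)^2$. So $\iota$ is an isomorphism on $\cL$, with inverse
\begin{equation}\label{eq:inverse}
\iota^{-1}(a)=c\bigl(a+\chi(\delta)^{-1}\Phi_\delta a\bigr).
\end{equation}

(2) Passing a strand through $\gamma$ in $M$ amounts to sliding it over $\gamma'$ in $M'$. So $\mu$ is well defined on skein modules. Every ribbon knot can be moved off $\gamma$, so $\mu$ descends to $\cL$. Composing with the reversed handle adds $\varpi(\gamma)$ together with a $\varpi$-colored meridian of $\gamma$, and divides by $2\Delta$. The composite is thus $\frac12(1+F_\gamma)$, which is the identity of $\cL(M)$. The other composite is the identity by symmetry.
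\end{proof}

Put $\lambda=\sqrt{\Delta/2}$. Let $W\colon M\to M'$ be a connected pin bordism between nonempty connected closed $3$-manifolds. Choose a handle decomposition ordered by index, with $h_i$ handles of index $i$. The levels $N$ and $N'$ just below and just above the $2$-handles are connected.

The manifold $M$ minus some balls is contained in $N$. This gives $\iota\colon\cL(M)\to\cL(N)$, which is an isomorphism by Lemma~\ref{lem:surgery} after canceling the $0$-handles. Turning $W$ upside down gives $\iota'\colon\cL(M')\to\cL(N')$. Define
\[
\Psi(W)=(\lambda^{h_4-h_3}\iota')^{-1}\circ\mu\circ\dots\circ\mu\circ(\lambda^{h_0-h_1}\iota)\colon\cL(M)\to\cL(M'),
\]
with one factor $\mu$ for each $2$-handle.

\begin{lem}\label{lem:Psi}
The isomorphism $\Psi(W)$ does not depend on the handle decomposition. Moreover, $\Psi(\ol W)=\Psi(W)^{-1}$ and $\Psi(W'\circ W)=\Psi(W')\Psi(W)$.
\end{lem}

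\begin{proof}
By construction, turning a decomposition upside down inverts $\Psi$. By Cerf's theorem~\cite{Cer}, \cite[Theorem 4.2.12]{GS}, two ordered decompositions are related by isotopies, handle slides, and the creation or removal of canceling pairs. By the upside-down symmetry, we need only check the moves that involve indices at most $2$.

During moves among $0$- and $1$-handles, their feet in $M$ generically avoid a given link. So these moves do not change $\iota$, and they do not change $h_0-h_1$. The maps $\mu$ are natural under diffeomorphisms, and they commute for disjoint handles. Isotopies act trivially on skein modules. A slide of $2$-handles is an isotopy in an intermediate level, so it has no effect either.

Consider a canceling pair of indices $1$ and $2$. The belt circle of the $2$-handle is parallel to a small circle in the belt sphere of the $1$-handle. This circle bounds a disc in the other direction, disjoint from the given link. The pair therefore contributes $\lambda^{-1}(2\Delta)^{-1/2}\Delta=1$.

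For composition, choose decompositions without $0$- and $4$-handles. We must reorder the handles of $W'\circ W$ by index. Seen from the level between them, two consecutive handles of decreasing index are two handles of index at most $2$, which by general position are attached in disjoint places. Their maps form a commutative square of isomorphisms. So exchanging the two handles does not change the composite.
\end{proof}

Write $W^\circ$ for $W$ with an open $4$-ball removed. For a connected pin $4$-manifold $W$ with nonempty connected boundary $M$, put
\[
v(W)=\Psi(W^\circ)(1)\in\cL(M).
\]
This vector is a basis of $\cL(M)$. For closed connected $W$, put $\beta(W)=v(W^\circ)\in\cL(S^3)=\C$. Extend $\beta$ multiplicatively to disjoint unions. For two fillings of the same $M$, Lemma~\ref{lem:Psi} gives
\begin{equation}\label{eq:fillings}
v(W)=\beta(\ol{W'}\circ W)\,v(W').
\end{equation}

\begin{prop}\label{prop:beta}
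We have $\kappa=1$, and $\beta$ is a character of $\Omega_4^{\Pin^+}$ with $\beta(\KK)=-1$.
\end{prop}

\begin{proof}
We check that $\beta$ is unchanged by attaching a five-dimensional pin handle. By symmetry, we may assume that its index is at most $2$. Clearly $\beta(S^4)=1$, which settles index $0$.

A $1$-handle either takes the connected sum of two components, or adds a connected summand that is the double of a $4$-ball with a $1$-handle. By Lemma~\ref{lem:Psi}, $\beta$ is multiplicative under connected sum, and it equals $1$ on doubles.

A $2$-handle replaces $S^1\times D^3$ by $D^2\times S^2$. The union of these two pieces is $S^4$, so they have the same vector $v$ by~\eqref{eq:fillings}. Their complement is connected, and Lemma~\ref{lem:Psi} shows that $\beta$ is unchanged.

The K3 surface has a handle decomposition with one $0$-handle, $22$ handles of index $2$, and one $4$-handle~\cite[\S8.3]{GS}. The belt circles form a framed link as in Proposition~\ref{prop:cat}(3). Hence $\beta(\KK)=(2\Delta)^{-11}\cdot\bigl(-(2\Delta)^{11}\bigr)=-1$. Since $\Omega_4^{\Pin^-}=0$~\cite{KT}, we must have $\kappa=1$.
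\end{proof}

\subsection{The boundary theory}
Extend $\beta$ to a functor as in \S\ref{s:TO}. Let $M$ be a connected closed pin$^+$ $3$-manifold that bounds. By~\eqref{eq:fillings}, the rule $v(W)\mapsto\beta(W)(1)$ is an isomorphism $\cL(M)\cong\beta(M)$ that does not depend on the filling $W$. These isomorphisms carry $\Psi$ to $\beta$ on connected bordisms. Define
\[
Z_Q(M)=\lambda^{-1}[\varnothing]\in\cL(M)\cong\beta(M),
\]
where $[\varnothing]$ is the class of the empty link. Put $Z_Q(M)=0$ if $M$ is connected and does not bound, and extend multiplicatively. Diffeomorphisms preserve the empty link, and the lines of bounding manifolds are even. So (Z1) holds.

\begin{lem}\label{lem:vacuum}
$Z_Q$ satisfies \textup{(Z3)} with the constant $\lambda$.
\end{lem}

\begin{proof}
For a disc $D$ we have $v(D)=[\varnothing]$. Let $U$ be a $1$-handle. If it is attached to a single component, then either that component does not bound and both sides of (Z3) vanish, or $\Psi(U)[\varnothing]=\lambda^{-1}[\varnothing]$ gives the claim.

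Suppose that $U$ joins components $M_1$ and $M_2$. Assume first that they have connected fillings $W_1$ and $W_2$. Taking the union of links gives a map $\cL(M_1)\otimes\cL(M_2)\to\cL(M_1\#M_2)$. Such maps commute with handle maps away from the neck. So this map sends $v(W_1)\otimes v(W_2)$ to $v(W_1\natural W_2)$, which means that it equals $\beta(U)$. It sends $[\varnothing]\otimes[\varnothing]$ to $[\varnothing]$, as required. If exactly one of $M_1,M_2$ bounds, both sides vanish.

If neither bounds, then $M_1\#M_2$ bounds, because $\Omega_3^{\Pin^+}=\Z/2$~\cite{KT}. We must show that $[\varnothing]=0$ in $\cL(M_1\#M_2)$. Give all tori their Lie group spin structures, and let $Y$ be a pin$^+$ mapping torus of a reflection of $T^2$. Then $Y\times S^1$ is the mapping torus of an orientation-reversing map $r$ of $T^3$. The torus $T^3$ bounds a spin manifold $E$ of signature $-8$, the complement of a regular fiber in the rational elliptic surface. So $Y\times S^1$ is bordant to two copies of $E$ glued by $r$. This is a spin manifold of signature $\pm16$, so $\beta(Y\times S^1)=-1$.

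It follows that $Y$ generates $\Omega_3^{\Pin^+}$, and that $\beta(M_2\times S^1)=-1$. With the bounding circle instead, the value is $1$. These two products are the mapping tori of the two lifts of $\id_{M_2}$ to the pin structure. Hence fermion parity $(-1)^F$ acts on $\beta(M_2)$ by $-1$.

The automorphism $\id\sqcup(-1)^F$ of $M_1\sqcup M_2$ extends over $U$, by rotating the handle through $2\pi$ along its core. We obtain an automorphism of $M_1\#M_2$ that acts by $-1$ on $\cL(M_1\#M_2)$. It fixes $[\varnothing]$, so $[\varnothing]=0$.
\end{proof}

Now let $M$ be a connected pin$^+$ $3$-manifold with nonempty boundary, and let $\widehat M=\partial(M\times[0,1])$ be its double. For $a,b\in\cS(M)$, define $\langle a,b\rangle\in\C$ by
\[
[\ol a\cup b]=\langle a,b\rangle\,v(M\times[0,1])\quad\text{in }\cL(\widehat M).
\]

\begin{lem}\label{lem:positive}
The space $\cS(M)$ is finite-dimensional, and $\langle\,,\rangle$ is positive semidefinite.
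\end{lem}

\begin{proof}
Write $M$ as a handlebody $H$, not necessarily orientable, with $2$-handles attached along disjoint curves $\gamma_l\subset\partial H$. Then $\cS(H)\to\cS(M)$ is onto. Choose discs $D_1,\dots,D_g$ that cut $H$ into a ball. By Proposition~\ref{prop:cat}(2), $\cS(H)$ is spanned by links meeting each $D_j$ in at most four points. So it is finite-dimensional.

\emph{Step 1: the handlebody.} The doubles of the $D_j$ are spheres in $\widehat H$. Cutting along all of them gives $c\colon\cS(\widehat H)\to\cS(S^3)=\C$. We claim that $(a,b)=c(\ol a\cup b)$ is positive semidefinite on $\cS(H)$.

Let $\mathcal H$ be the direct sum of the tangle spaces of the cut ball with at most four standard endpoints on each of the $2g$ copies of the discs. By Proposition~\ref{prop:cat}(1), it is a Hilbert space, with inner product $[a,b]=(-1)^nQ(\ol a\cup b)$ on a summand with $2n$ endpoints.

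Let $R=\bigoplus_{m,n\le4}\Hom(X^m,X^n)$. A summand is zero unless $m\equiv n\bmod2$. For $e\in\Hom(X^m,X^n)$, put $e^\dagger=(-1)^{(m-n)/2}\,\ol e$, where the mirror is horizontal. Let $\Tr$ be $(-1)^n$ times the categorical trace on $\End(X^n)$. By Proposition~\ref{prop:cat}(1) again, $R$ is a $C^*$-algebra with faithful positive trace $\Tr$. Stacking tangles on the two copies of $D_j$ makes $\mathcal H$ an $R$-bimodule. The sign in $\dagger$ makes both actions $*$-representations, and the actions for different $j$ commute.

If $(e_k)$ is an orthonormal basis of $\Hom(X^m,X^n)$ for $\Tr$, then its dual basis for the categorical trace is $((-1)^me_k^\dagger)$. If $b$ meets $D_j$ in $m_j$ points, these signs multiply to $(-1)^{\sum m_j}$, which is the sign in $[\,,]$. Therefore
\[
(a,b)=[a,T_1\cdots T_g\,b],\qquad T_j\,b=\sum_ke_k\,b\,e_k^\dagger,
\]
where the sum runs over an orthonormal basis of $R$ acting at $D_j$. A block of $r\times r$ matrices in $R$, with elementary matrices $e_{uv}$, contributes a positive multiple of $b\mapsto\sum_{u,v}e_{uv}\,b\,e_{vu}$. This is $r$ times an orthogonal projection. So the $T_j$ are commuting positive operators, and the claim follows.

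\emph{Step 2: the general case.} Thickening the handles of $M$ gives a handle decomposition of $M\times[0,1]$. Its $2$-handles are attached along the curves $\gamma_l\subset\partial H\subset\widehat H$, with the surface framing. Choose ribbon knots $\delta_j\subset\partial H$ such that $\delta_j$ crosses $D_j$ once and misses the other discs. Inverting the handle maps by Lemma~\ref{lem:surgery}(2) and~\eqref{eq:inverse} gives, for $a,b\in\cS(H)$,
\[
\langle a,b\rangle=\text{(positive constant)}\cdot\Bigl(a,\ \prod_j\bigl(1+\chi(\delta_j)^{-1}\Phi_{\delta_j}\bigr)\prod_l\varpi(\gamma_l)\,b\Bigr).
\]
Each factor acts by inserting a skein $u$ in a collar of $\partial H$. The adjoint of such an operator for $(\,,)$ is insertion of $\ol u$. The factors commute, because the $\gamma_l$ are disjoint and $f$ is transparent. It remains to see that each factor is positive on the Hilbert space obtained from $(\,,)$.

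The operator $\varpi(\gamma_l)$ is self-adjoint and satisfies $\varpi^2=\Delta\varpi$, so it is positive. Mirror reflection and conjugation preserve $f$, the only nontrivial transparent simple object. So the adjoint of $\Phi_{\delta_j}$ is again an $f$-colored loop on $\delta_j$. Any two such loops are proportional, since $\End(f)=\C$. Thus $\chi(\delta_j)^{-1}\Phi_{\delta_j}$ is a normal involution, hence self-adjoint, and adding $1$ to it gives a positive operator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The K3 surface represents $8\in\Omega_4^{\Pin^+}\cong\Z/16$~\cite{KT}, so $\beta$ is a generator by Proposition~\ref{prop:beta}. Only (Z2) is left to check.

Let $M_1,\dots,M_n$ have boundary $\Sigma$. Bordisms $Y_i\colon M_i\to M_i'$ relative to $\Sigma$ give bordisms $M_{ij}\to M'_{ij}$, made of $Y_j$ and the mirror image of $Y_i$. These respect the products of lines, because $\ol Y_j\circ Y_j$ is bordant to a cylinder. So they carry matrix units to matrix units. If $Y_i$ consists of $n_i$ handles of index $1$, then Lemma~\ref{lem:vacuum} gives $z'_{ij}=\lambda^{n_i+n_j}z_{ij}$. This changes neither positivity nor rank. Adding a disjoint $3$-ball to every $M_i$ only multiplies the Gram matrix by $\lambda^{-1}$. We may therefore assume that $\Sigma$ is nonempty and that all $M_i$ are connected, and we may attach $1$-handles freely.

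If $M_{ij}$ does not bound, then $z_{ij}=0$. Since $\Omega_3^{\Pin^+}=\Z/2$, the Gram matrix has at most two diagonal blocks, and we treat one of them. All $M_i$ in it are bordant relative to $\Sigma$ to a connected manifold $M_0$, chosen in advance for this bordism class. Choose connected bordisms $M_i\to M_0$ with ordered handles of indices $1$, $2$ and $3$.

Absorb the $1$-handles into the $M_i$. Regard the $3$-handles as $1$-handles attached to $M_0$, and attach all of them, for all $i$ and in disjoint places, to obtain $M_*$. Attach to each $M_i$ the handles that came from the other bordisms. Now each $M_i$ is joined to $M_*$ by $2$-handles alone. These send the empty link to a real skein $a_i\in\cS(M_*)$, and the mirror handles send it to $\ol a_i$. Hence
\[
z_{ij}=\lambda^{-1}\langle a_i,a_j\rangle.
\]
This matrix is positive semidefinite by Lemma~\ref{lem:positive}. In its second variable, $\langle\,,\rangle$ factors through $\cL(M_*)$, which is isomorphic to $\cL(M_0)$ by Lemma~\ref{lem:surgery}(1). So the rank is at most $\dim\cS(M_0)$, which is finite and independent of the $M_i$.
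\end{proof}

\section{Proofs of the classification and examples}\label{s:proofs}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The first assertion is Proposition~\ref{prop:triv}. For the second, we first find a finite extension $B_1\to B$, possibly the identity, and a topological order $Z_1$ for $B_1$. Its anomaly $\alpha_1$ will have finite order, be trivial on instantons, and agree with $\alpha$ on K3.

If $\alpha(\KK)=1$, take $B_1=B$ and the trivial theory.

Suppose that $B$ has no time reversal. Take $B_1=B$ and lift $\xi$ to $B\SO$. The Reshetikhin--Turaev theory of the modular category $\SU(2)_k$ is a unitary TQFT with a one-dimensional state space on $S^2$~\cite{Tur,Wen}. Its anomaly is $e^{\pm2\pi ic\,\mathrm{sign}/8}$, where $c=3-6/(k+2)$. For $k+2=12N$, the value on K3 is $e^{\pm2\pi i/N}$. Since $\alpha(\KK)$ is a root of unity, a product of copies of such a theory will do.

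Suppose that $B$ has time reversal and $\alpha(\KK)\neq1$. Then $\alpha(\KK)=-1$ by Lemma~\ref{lem:fiber}. Let $B_1\to B$ be the extension by $\Z/2$ that trivializes $w_2(\xi)$. Then $B_1$ maps to $B\Pin^+$ over $\BO$, and we take $Z_1$ to be the pullback of $Z_Q$.

In each case $\alpha_1$ is trivial on instantons, by Proposition~\ref{prop:nogo}. Apply Proposition~\ref{prop:triv} to $\alpha\alpha_1^{-1}$ on $B_1$. We get a finite solvable extension $\wt B\to B_1$ on which $\alpha$ and $\alpha_1$ agree as characters. They are then isomorphic as functors. So the pullback of $Z_1$ to $\wt B$ is a topological order whose anomaly is the pullback of $\alpha$. Gauge it along $\wt B\to B$ using Lemma~\ref{lem:gauge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Part (1) follows from Proposition~\ref{prop:nogo} and Theorem~\ref{thmB}. In part (2), necessity is again Proposition~\ref{prop:nogo}. Conversely, a deformation class trivial on $\cI\cap\Tors\Omega_4^B$ defines a character of a finite subgroup of the finitely generated group $\Omega_4^B/\cI$. Extend it to a character of finite order, and apply part (1).
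\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Lie}]
Here $\ker\xi_*=\pi_3G$ is free abelian on the simple ideals $\fh$, so the $i_\fh$ generate $\cI$. Isomorphisms of compact simple Lie algebras preserve the Cartan $3$-form, and hence the preferred generator of $\pi_3$. By the description of the action of loops in Lemma~\ref{lem:fiber},
\[
i_{g\fh}=(-1)^{s(g)}\,i_\fh\qquad(g\in G).
\]
So $\cI$ is generated by one class for each orbit of ideals, and $2i_\fh=0$ if an antiunitary element preserves $\fh$.

Suppose that no antiunitary element preserves $\fh$. Sum the Killing forms of the ideals $g\fh$ in its orbit, with the signs $(-1)^{s(g)}$, which are now well defined. The associated Chern--Weil form is twisted by the orientation bundle. Its integral is a homomorphism $\Omega_4^B\to\R$ that is nonzero on $i_\fh$ and zero on the classes of the other orbits. Hence $\cI\cap\Tors\Omega_4^B$ is generated by the classes of the first kind. Now apply Theorem~\ref{thmA}(2).
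\end{proof}

\subsection{Examples}

\begin{example}[Finite fermionic symmetries]
For finite $G$ we have $\cI=0$, so every deformation class is realized. The kernel of the map from $\Omega_4^B$ to the homology theory dual to supercohomology is the image of $\Omega_4^{\mathrm{Spin}}$, which is generated by $[\KK]$. So Theorem~\ref{thmB} says that symmetry extension reaches exactly the supercohomology anomalies. This much parallels the (3+1)d result of~\cite{DYY1}. In (3+1)d the other anomalies enforce gaplessness. In (2+1)d they are carried by gaugings of Chern--Simons theories.
\end{example}

\begin{example}[Class DIII]
For $B=B\Pin^+$, all sixteen anomalies are realized. The even ones are realized by finite gauge theories, and no finite extension trivializes an odd one.
\end{example}

\begin{example}[$\SU(2)$ with time reversal]
For bosons with $G=\SU(2)\times\Z/2^T$, the group $\Omega_4^B$ is $(\Z/2)^3$, and the instanton is detected by $c_2\bmod2$. Exactly four of the eight anomalies are realized. Similarly, the class CI anomaly of~\cite{WS} has $\theta=\pi$, so it equals $-1$ on the instanton. There is only one simple ideal, so the realized anomalies of class CI form a subgroup of index two.
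\end{example}

\begin{example}[Spin systems]
For bosons with $G=\SO(3)\times\Z/2^T$, all Stiefel--Whitney numbers of an instanton on $S^4$ vanish. They detect unoriented bordism, so $\cI=0$. By naturality, this remains true after multiplying $G$ by any wallpaper group. Every anomaly of finite order for such a symmetry, including those of Lieb--Schultz--Mattis type, is therefore carried by a topological order.
\end{example}

\section{Conclusion and discussion}\label{s:conclusion}

Two kinds of $4$-manifolds decide the fate of a (2+1)d anomaly. Instantons on $S^4$ decide whether a topological order can carry it. The K3 surface decides whether a finite gauge theory is enough, and when it is not, one Chern--Simons input repairs the failure. Several questions remain.
\begin{enumerate}
\item The group $K$ produced by Proposition~\ref{prop:triv} can be large. What is the smallest total quantum dimension of a topological order with a given anomaly?
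\item Which anomalies can be carried by abelian anyons alone?
\item Which of the theories in Theorem~\ref{thmB} arise on the surface of a lattice model with an on-site symmetry?
\end{enumerate}

\appendix

\section{The skein category of $Q$}\label{app}

We prove Proposition~\ref{prop:cat} by embedding $\cA$ in a modular category. Standard facts about modular categories and their link invariants can be found in~\cite{Tur}.

\subsection*{The skein relation}
The unitary modular category $\SU(2)_6$ has simple objects of spin $j=0,\frac12,\dots,3$, with twists $\theta_j=e^{\pi ij(j+1)/4}$. Its central charge is $9/4$. Let $x$ be the object of spin $1$. It is symmetrically self-dual, with dimension $1+\sqrt2$ and twist $i$. On the summands of spin $2$, $1$ and $0$ in $x\otimes x$, the braiding $\sigma$ has eigenvalues $e^{\pi i/4}$, $-e^{-\pi i/4}$ and $-i$. Writing $e$ for the cap followed by the cup, we get
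\[
\sigma-\sigma^{-1}=i\sqrt2\,(1-e).
\]

Let $\mathcal D$ be the semion category given by the Kauffman bracket at $A=e^{\pi i/6}$. It is modular, with simple objects $1$ and $y$. The object $y$ has loop value $-1$ and twist $-i$. On $y\otimes y$, the crossing is $i\cdot\id$ and $e=-\id$.

Put $\cM=\SU(2)_6\boxtimes\mathcal D$ and $X=x\boxtimes y$. Then $X$ has twist $1$ and loop value $-(1+\sqrt2)$. Its braiding is $i\sigma$, and its cap-cup is $-e$. Since
\[
i\sigma+(i\sigma)^{-1}=-\sqrt2\,\bigl(1+(-e)\bigr),
\]
the link invariant of $X$ satisfies~\eqref{eq:skein}. So it equals $Q$.

\subsection*{Tangles span all morphisms}
The space $\Hom(1,y^n)$ is zero for odd $n$. For even $n$ it is a line, on which every tangle is nonzero. So it suffices to show that tangles span $\Hom(1,x^n)$ for even $n$.

This space is spanned by trivalent graphs~\cite{FK}, and such a graph has an even number of vertices because $n$ is even. Any two vertices can be dragged into a small ball, at the cost of introducing crossings. There they form a multiple of the projection $\Pi$ of $x^3$ onto its unique trivial summand. It remains to write $\Pi$ as a combination of braids.

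Consider the subobject of $x^3$ on which both braid generators $\sigma_1,\sigma_2$ act by $-e^{-\pi i/4}$. It contains the trivial summand. On a summand of spin $j$ in it, the full twist $(\sigma_1\sigma_2)^3$ equals both $(-e^{-\pi i/4})^6=i$ and $\theta_j\theta_1^{-3}=i\theta_j$. For $j=1,2,3$ we have $\theta_j=i,-i,-1$, so $j=0$. Thus $\Pi$ is the orthogonal projection onto a joint eigenspace of the unitaries $\sigma_1,\sigma_2$. It lies in the finite-dimensional $*$-algebra they generate, which is spanned by braids.

The trace pairings of $\cM$ are nondegenerate. Hence a combination of tangles is negligible exactly when it vanishes in $\cM$, and $\cA$ is the full subcategory of $\cM$ generated by $X$.

\subsection*{Proof of (1)}
In $\SU(2)_6$, the mirror image of a tangle evaluates to its adjoint, by unitarity. In $\mathcal D$, every tangle with $2n$ endpoints is a multiple of a fixed crossingless one. Mirror reflection conjugates the coefficient, and the double of a crossingless tangle evaluates to $(-1)^n$. So $(-1)^nQ(\ol a\cup b)$ is the tensor product of two positive definite forms.

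\subsection*{Proof of (2)}
By the fusion rules, the simple summands of the powers of $X$ are the eight objects $j\boxtimes1$ and $j\boxtimes y$ with $j=0,1,2,3$. Each of them occurs in $X^3$ or $X^4$. Let $f=3\boxtimes1$. It occurs in $X^4$, and it is invertible of order two, with dimension $1$ and twist $-1$. Its double braiding with an object of spin $j$ is $(-1)^{2j}$. So $\cA$ is the centralizer of $f$ in $\cM$. By M\"uger's double centralizer theorem~\cite{Mug}, the transparent simple objects of $\cA$ are $1$ and $f$, and $\dim\cM=2\Delta$.

\subsection*{Proof of (3)}
We use the argument behind the spin refinement of Kirby and Melvin~\cite{KM}. The Kirby color of $\cM$ is $\varpi_0+\varpi_1$, where $\varpi_0=\varpi$ and $\varpi_1$ collects the half-integer spins. Color the $k$th component of the link by $\varpi_{\epsilon_k}$, with $\epsilon_k\in\{0,1\}$, and let $(\ell_{jk})$ be the linking matrix.

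Since $f\varpi_\epsilon=\varpi_\epsilon$, adding an $f$-colored parallel of the $j$th component does not change the evaluation. Unlinking this parallel instead multiplies the evaluation by $(-1)^{\ell_{jj}+\sum_k\ell_{jk}\epsilon_k}$. The linking matrix is even and unimodular, so the evaluation vanishes unless all $\epsilon_k$ are $0$. We may therefore replace $\varpi$ by the full Kirby color of $\cM$.

The Gauss sum of $\mathcal D$ is $1-i$. So the Gauss sums of $\cM$ are $(2\Delta)^{1/2}\zeta^{\pm1}$, where
\[
\zeta=e^{9\pi i/16}\,e^{-\pi i/4}=e^{5\pi i/16}.
\]
Surgery on the link gives $S^3$. By the Reshetikhin--Turaev theorem, the link evaluates to $(2\Delta)^{n/2}\zeta^{\pm16}=-(2\Delta)^{n/2}$. \qed

\end{document}
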